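\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\dR}{\mathbb{R}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\gap}{\mathfrak{e}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Optimal maps under synthetic Ricci bounds]{Regularity and stability of optimal transport maps on spaces with synthetic Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

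\begin{abstract}
We prove the Monge--Mather shortening principle on every $\RCD(K,N)$ space with $N<\infty$: the distances between two geodesics of an optimal transport at different interior times are uniformly comparable. Up to the endpoints a H\"older estimate holds, while the Lipschitz estimate is false.

We then show that the optimal map between absolutely continuous measures is bi-Lipschitz away from sets of small measure, with a polynomial bound. In particular it is approximately differentiable almost everywhere and solves the Jacobian equation. Finally, for any source with bounded density, the optimal map depends H\"older continuously on the target. This answers the quantitative stability problem for optimal maps in the RCD setting. Only the lower Ricci bound, the dimension bound and the size of the supports enter the constants, so the estimates are new for Riemannian manifolds as well.
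\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to show that a \emph{lower Ricci curvature bound alone} controls how the geodesics of an optimal transport move relative to each other. From this control we derive the differentiability and the quantitative stability of optimal maps on $\RCD$ spaces.

On a smooth manifold such results rest on the semiconcavity of the squared distance, which is a matter of sectional curvature. A Ricci bound controls only the Laplacian. Honda--Zhang \cite{HZ} recently showed how much this Laplacian bound gives on an $\RCD$ space whose geodesics all extend by a definite amount. We apply their mechanism along the geodesics of an optimal transport, where it needs no assumption on the injectivity radius.

\subsection{Background on optimal maps}
Throughout, optimality refers to the cost $\dist^2/2$, and a \emph{geodesic} is a minimizing curve $\gamma:[0,1]\to X$ of constant speed $|\dot\gamma|=\dist(\gamma_0,\gamma_1)$. Two geodesics $\gamma,\sigma$ form a \emph{monotone pair} if
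\begin{equation}\label{monotone}
\dist(\gamma_0,\gamma_1)^2+\dist(\sigma_0,\sigma_1)^2\le \dist(\gamma_0,\sigma_1)^2+\dist(\sigma_0,\gamma_1)^2.
\end{equation}
Any two geodesics of the same optimal transport form such a pair.

On a closed Riemannian manifold, the \emph{shortening principle} of Monge and Mather \cite{Mather}, \cite[Chapter 8]{Villani} says that \eqref{monotone} implies $\dist(\gamma_t,\sigma_t)\le C\dist(\gamma_{1/2},\sigma_{1/2})$ for all $t$. Optimal maps between absolutely continuous measures are differentiable almost everywhere and solve a Jacobian equation, by McCann \cite{McCann} and Cordero-Erausquin--McCann--Schmuckenschl\"ager \cite{CMS}. Their H\"older dependence on the target was proved by Delalande--M\'erigot \cite{DM} in $\dR^n$ and by Kitagawa--Letrouit--M\'erigot \cite{KLM} on manifolds, for sources with density bounded above and below on suitable domains.

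Villani raised the question of a shortening principle on singular spaces, for Alexandrov spaces, in \cite[Chapter 8]{Villani}. Semiconcavity is still available there; see Petrunin \cite{Petrunin}. On $\RCD(K,N)$ spaces, Gigli--Rajala--Sturm \cite{GRS} proved that an absolutely continuous source has a unique optimal plan, which is induced by a map. Deng \cite{Deng}, extending the work of Colding--Naber \cite{CN}, proved that geodesics do not branch. The estimates in these two papers, and those of Kapovitch--Li \cite{KL}, concern most of the geodesics near a given one, and not a prescribed pair. The stability problem for spaces with synthetic curvature bounds was raised in \cite{KLM}. Han--Zhu \cite{HanZhu} solved it for Kantorovich \emph{potentials} on $\RCD$ spaces, and for \emph{maps} on Alexandrov spaces.

\subsection{Main regularity results}
Let $X=(X,\dist,\meas)$ be an $\RCD(K,N)$ space for some $K\in\dR$ and some $N\in[1,\infty)$. To our knowledge the following questions have remained open, even for Ricci limit spaces.
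\begin{enumerate}
\item[(Q1)] Does the shortening principle hold on $X$?
\item[(Q2)] Are optimal maps on $X$ differentiable almost everywhere, and do they solve the Jacobian equation?
\item[(Q3)] Do optimal maps on $X$ depend H\"older continuously on the target?
\end{enumerate}
We answer all three, with no non-collapsing assumption. Fix a closed ball $\sB=\bar B_D(o)$. In the statements below, $C$ and $\beta\ge1$ depend only on $K,N,D$, and
\[
\alpha:=\frac{1}{2+2\beta}.
\]

\begin{theorem}[Shortening principle]\label{thm:short}
Let $\gamma,\sigma$ be a monotone pair of geodesics with endpoints in $\sB$, and put $\rho(t):=\dist(\gamma_t,\sigma_t)$.
\begin{enumerate}
\item For all $0<t_0\le t_1<1$,
\[
Q^{-1}\rho(t_0)\le\rho(t_1)\le Q\rho(t_0),\qquad\text{where}\quad Q:=4\left(\frac{t_1(1-t_0)}{t_0(1-t_1)}\right)^{\beta}.
\]
\item For all $t\in[0,1]$, we have $\rho(t)\le C\rho(1/2)^{2\alpha}$.
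\end{enumerate}
\end{theorem}

We make three comments. First, the theorem concerns every monotone pair, with no exceptional set. Two geodesics with the same initial point always satisfy \eqref{monotone}, so it is a quantitative form of Deng's non-branching theorem, which the proof does not use. Second, when $K\ge0$, scaling shows that $\beta$ depends only on $N$. Third, the H\"older exponent in (2) cannot be replaced by $1$, and it must tend to $0$ as $N\to\infty$; see Section \ref{ss:example}.

For infinitesimally close geodesics in a smooth manifold, (1) is a Jacobi field estimate of the kind found in \cite{DW,CN}. That estimate cannot be integrated to give (1), because $\gamma$ and $\sigma$ need not be joined by a family of transport geodesics.

\begin{corollary}[Interior times of a Wasserstein geodesic]\label{cor:interp}
Let $(\mu_t)$ be a $W_2$-geodesic between arbitrary probability measures on $\sB$. For $0<t_0\le t_1<1$, there is an optimal map from $\mu_{t_0}$ to $\mu_{t_1}$ which is a $Q$-bi-Lipschitz homeomorphism between their supports.
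\end{corollary}

We turn to (Q2). Let $n$ be the essential dimension of $X$, and let $\theta$ be the density of $\meas$ with respect to $\haus^n$; see Section \ref{ss:rect}, where approximate differentials are also recalled. For $A\ge1$, denote by $\mathcal P_A$ the set of probability measures $\mu$ on $\sB$ with $\mu\le A\,\meas/\meas(\sB)$.

\begin{theorem}[Regularity of optimal maps]\label{thm:reg}
Let $\mu=f_0\meas$ and $\nu=f_1\meas$ be probability measures with finite second moments, and let $T$ be the optimal map from $\mu$ to $\nu$.
\begin{enumerate}
\item If $\mu,\nu$ are supported in $\sB$, there is a Borel function $G:X\to[1,\infty]$, finite $\mu$-a.e., such that $T$ is $L$-bi-Lipschitz on $\{G\le L\}$ for every $L\ge1$. If $\mu,\nu\in\mathcal P_A$, then
\[
\mu(\{G>L\})\le CA\,L^{-\alpha}.
\]
\item In general, $T$ is approximately differentiable at $\mu$-a.e. $x$, its differential $DT(x)$ is invertible, and
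\begin{equation}\label{jacobian}
f_0(x)\,\theta(x)=f_1(T(x))\,\theta(T(x))\,|\det DT(x)|.
\end{equation}
\end{enumerate}
\end{theorem}

In contrast with the smooth case, the absolute continuity of the target is needed. Without it, $T$ may fail to be Lipschitz on every set of positive measure; see again Section \ref{ss:example}.

\subsection{Main stability result}
The answer to (Q3) allows arbitrary targets. We equip $X\times X$ with the sum of the two distances.

\begin{theorem}[H\"older stability]\label{thm:stab}
Let $\mu\in\mathcal P_A$, and let $\mu',\nu,\nu'$ be arbitrary probability measures on $\sB$.
\begin{enumerate}
\item The optimal maps $T$ from $\mu$ to $\nu$ and $T'$ from $\mu$ to $\nu'$ satisfy
\[
\int_X\dist(T(x),T'(x))\di\mu(x)\le CA\,W_1(\nu,\nu')^{\alpha}.
\]
\item If $\pi$ is the optimal plan from $\mu$ to $\nu$ and $\pi'$ is any optimal plan from $\mu'$ to $\nu'$, then
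\[
W_1(\pi,\pi')\le CA\,\big(W_1(\mu,\mu')+W_1(\nu,\nu')\big)^{\alpha}.
\]
\end{enumerate}
\end{theorem}

Compared with the results for maps in \cite{KLM,HanZhu}, we need no sectional curvature bound, no lower bound on the density, and no condition on the shape of the support. On the other hand, our exponent is not explicit, and we do not claim to improve the exponents known on a fixed manifold.

\subsection{Strategy of the proofs and plan of the paper}
The model is the following argument of \cite[Sections 1.4 and 3.8]{HZ}, whose first step goes back to Anderson--Cheeger \cite{AC}. If geodesics extend, Laplacian comparison applied from both ends bounds $\Delta\dist_x$ on both sides. The Bochner inequality and the eikonal equation turn this into a square-root modulus of continuity for angles, after telescoping over scales.

We replace $\dist_x$ by the interpolated Kantorovich potential $\phi_t$, and the eikonal equation by the Hamilton--Jacobi equation. A transport geodesic extends beyond each of its interior points. Hence comparison from both ends bounds the difference quotients $(P_s\phi_t-\phi_t)/s$ of the heat flow on both sides along it. The bound degenerates like $1/t$ at the initial time, but for almost every initial point this degeneration stops (Proposition \ref{prop:twosided} and Lemma \ref{lem:weak}). The Bochner inequality, in its integrated Bakry--\'Emery form, then shows that the heat kernel centered at $\gamma_t$ is nearly transported by the gradient of the smoothed potential (Lemma \ref{lem:kernel}). Two such kernels are nearly transported by the same vector field, whose divergence is under control. This gives a square-root modulus of continuity for $t\mapsto\log p_{2s}(\gamma_t,\sigma_t)$, uniformly in $s$, as long as $\rho^2\le Cs$. By the Gaussian bounds, $\rho$ needs a definite time to double, and telescoping finishes the argument.

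Several other ideas are borrowed. Regularizing a distance function by the heat flow and estimating it along one geodesic is due to Colding--Naber \cite{CN}. Gigli--Mosconi \cite{GM} used the forward and backward potentials to obtain two-sided Laplacian bounds. Lemma \ref{lem:kernel} is a variant of Kuwada's duality \cite{Kuwada}. Bru\`e--Semola \cite{BS} used a kernel, the Green function, in place of the distance to estimate flows. The use of the duality gap for stability goes back to an argument of Ambrosio reported in \cite{GigliHolder}; in $\dR^n$, its combination with almost everywhere second order bounds is, as far as we know, due to M\'erigot \cite{Merigot}. Other recent estimates along individual geodesics of $\RCD$ spaces appear in \cite{LiWang,OAI}; they are not used here.

Section \ref{sec:pre} collects known facts and an example. Section \ref{sec:lap} proves the two-sided bounds, and Section \ref{sec:dist} the distortion estimate. The main theorems are deduced in Section \ref{sec:proofs}.

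\section{Preliminaries on RCD spaces and optimal transport}\label{sec:pre}

\subsection{Conventions}
We assume $\supp\meas=X$, and recall that $X$ is proper and geodesic and satisfies the Bishop--Gromov inequality. After rescaling the distance and weakening the bounds, we may assume
\[
D=1,\qquad K=-\kappa<0,\qquad N\ge2.
\]
The letters $C,c$ denote positive constants depending only on $\kappa$ and $N$, which may change from line to line. A geodesic with endpoints in $\sB$ has speed at most $2$ and stays in $\bar B_2(o)$. We denote by $\mathcal A$ the space of bounded Lipschitz functions in $W^{1,2}(X)$.

\subsection{Heat flow}
The heat flow $P_sf(x)=\int_Xp_s(x,y)f(y)\di\meas(y)$ has a continuous symmetric kernel of total mass one. We use three facts about it.

The first consists of the Gaussian bounds of Jiang--Li--Zhang \cite[Theorem 1.2 and Corollary 1.2]{JLZ}. There is $C_0=C_0(\kappa,N)\ge1$ such that, for $0<s\le2$,
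\begin{gather}
\frac{C_0^{-1}}{\meas(B_{\sqrt s}(x))}\,e^{-\frac{\dist(x,y)^2}{3s}}\le p_s(x,y)\le\frac{C_0}{\meas(B_{\sqrt s}(x))}\,e^{-\frac{\dist(x,y)^2}{5s}},\label{gauss}\\
|\nabla p_s(x,\cdot)|(y)\le\frac{C_0}{\sqrt s\,\meas(B_{\sqrt s}(x))}\,e^{-\frac{\dist(x,y)^2}{5s}}\quad\text{for $\meas$-a.e. $y$.}\label{gaussgrad}
\end{gather}
With the Bishop--Gromov inequality, they show that $p_s(x,\cdot)\in\mathcal A$ and that $x\mapsto p_s(x,\cdot)$ is a locally Lipschitz map from $X$ to $L^2(X)$.

The second is the pointwise Bakry--\'Emery estimate \cite[Section 6]{AGSrcd}, \cite{AGMR}. With $\lip$ denoting the local slope,
\begin{equation}\label{BE}
(\lip P_sf)^2(x)\le e^{2\kappa s}P_s(|\nabla f|^2)(x)\quad\text{for all $f\in\mathcal A$ and all $x\in X$.}
\end{equation}

The third is Gigli's Laplacian comparison \cite{Gigli}, which gives $\mathbf\Delta\,\dist(\cdot,y)^2\le C\meas$ on $B_4(y)$. Put $q_y:=\frac12\min\{\dist(\cdot,y)^2,9\}$. The chain rule, applied to smooth concave approximations of the truncation, gives $\mathbf\Delta q_y\le C\meas$ on $X$. Since $q_y$ is constant outside a compact set, integration along the heat flow yields
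\begin{equation}\label{lapcomp}
P_sq_y\le q_y+Cs\quad\text{on $X$, for all $s>0$.}
\end{equation}

\subsection{Rectifiability and differentials}\label{ss:rect}
This subsection is used only for (2) of Theorem \ref{thm:reg}. By \cite{MN,KM,BS}, there is an integer $n\le N$ such that the tangent cone is $\dR^n$ almost everywhere. Moreover, $\meas$-almost all of $X$ is covered by countably many disjoint Borel sets $U_i$, with bi-Lipschitz embeddings $\chi_i:U_i\to\dR^n$, on which $\meas=\theta\haus^n$ and $0<\theta<\infty$.

By Kirchheim's theorem \cite{Kirchheim}, $\chi_i^{-1}$ has a metric differential at $\chi_i(x)$ for a.e. $x\in U_i$. This is a norm on $\dR^n$, and it is Euclidean because the tangent cone is. Denote the resulting Euclidean space by $T_xX$. By the area formula of \cite{Kirchheim}, $\haus^n$ is given in the chart by the volume element of these norms.

A map $T$ is \emph{approximately differentiable} at $x\in U_i\cap T^{-1}(U_j)$ if $\chi_j\circ T\circ\chi_i^{-1}$ is so at $\chi_i(x)$. Its differential is viewed as a linear map $DT(x):T_xX\to T_{T(x)}X$, and $|\det DT(x)|$ is computed in orthonormal bases.

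\subsection{Kantorovich potentials}
\begin{definition}[Admissible function and gap]
A function $b:\sB\to[0,4]$ is \emph{admissible} if it is $2$-Lipschitz. For such $b$, $0\le t\le\frac12$ and $z\in X$, put
\begin{equation}\label{phi}
\phi_t(z):=\max_{y\in\sB}\left(b(y)-\frac{\dist(z,y)^2}{2(1-t)}\right)^+=\max_{y\in\sB}\left(b(y)-\frac{q_y(z)}{1-t}\right)^+.
\end{equation}
The \emph{gap} of $(x,y)\in\sB\times\sB$ is
\[
\gap_b(x,y):=\phi_0(x)+\tfrac12\dist(x,y)^2-b(y)\in[0,6].
\]
For a geodesic $\gamma$ with endpoints in $\sB$, we write $\gap_b(\gamma):=\gap_b(\gamma_0,\gamma_1)$.
\end{definition}

The two expressions in \eqref{phi} agree because $b\le4$. The function $\phi$ is $C$-Lipschitz in $(t,z)$ and vanishes for $z\notin B_4(o)$. In particular $t\mapsto\phi_t$ is a Lipschitz curve in $L^2(X)$. The function $-\phi_t$ is the Hopf--Lax evolution, at time $1-t$, of $-b$ extended by zero. Hence, by \cite[Section 3]{AGScalc},
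\begin{equation}\label{HJ}
\partial_t\phi_t+\tfrac12|\nabla\phi_t|^2\le0\quad\text{$\meas$-a.e., for a.e. $t$.}
\end{equation}
Applying \eqref{lapcomp} to each competitor in \eqref{phi}, and using $P_s\phi_t\ge0$, we get
\begin{equation}\label{lower}
P_s\phi_t\ge\phi_t-Cs\quad\text{on $X$.}
\end{equation}

\begin{lemma}[Duality and time reversal]\label{lem:dual}
We have the following.
\begin{enumerate}
\item For every optimal plan $\pi$ on $\sB\times\sB$, there is an admissible $b$ with $\gap_b=0$ on $\supp\pi$.
\item If $b$ is admissible, then so is $b^*:=4-\phi_0|_{\sB}$, and $\gap_{b^*}(y,x)\le\gap_b(x,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $z\in\sB$ the positive part in \eqref{phi} is superfluous, since $y=z$ is a competitor. By Kantorovich duality on the compact space $\sB$ \cite[Theorem 5.10]{Villani}, there are functions $u,b$ on $\sB$ with
\[
b(y)=\min_{x\in\sB}\big(u(x)+\tfrac12\dist(x,y)^2\big),\qquad u(x)=\max_{y\in\sB}\big(b(y)-\tfrac12\dist(x,y)^2\big),
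\]
and $b(y)-u(x)=\frac12\dist(x,y)^2$ on $\supp\pi$. Functions of these forms are $2$-Lipschitz on $\sB$. Adding a constant to both so that $\min b=0$ proves (1).

For the same reason $b^*$ is admissible. Its potential satisfies
\[
\phi^*_0(y)=\max_{x\in\sB}\big(4-\phi_0(x)-\tfrac12\dist(x,y)^2\big)\le4-b(y)\quad\text{for $y\in\sB$,}
\]
which proves (2).
\end{proof}

\subsection{A motivating example}\label{ss:example}
For $a>0$, let $Y=[0,\infty)\times\dR$ be the Grushin half plane, that is, the completion of the metric $\di r^2+r^{-4a}\di v^2$. With a suitable measure $r^k\di r\di v$, it is a Ricci limit space and an $\RCD(0,N)$ space for some $N=N(a)$; see \cite{PW,DHPW}. Translations in $v$ are isometries, and $(r,v)\mapsto(\lambda r,\lambda^{1+2a}v)$ multiplies distances by $\lambda$. Hence
\[
\dist\big((0,v),(0,v')\big)=c_a|v-v'|^{\frac1{1+2a}}\quad\text{for some $c_a>0$.}
\]

Since $r$ is $1$-Lipschitz, $\gamma_t=(1-t,0)$ and $\sigma_t=(1-t,v)$ form a monotone pair of geodesics. They satisfy $\rho(1/2)\le4^a|v|$ and $\rho(1)=c_a|v|^{1/(1+2a)}$. Letting $v\to0$ shows that the exponent in (2) of Theorem \ref{thm:short} is at most $1/(1+2a)$ on $Y$.

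For the same reason, $T(r,v):=(0,v)$ is an optimal map from the normalized measure on $[1,2]\times[0,1]$ to its image. By Fubini's theorem, every subset of positive measure contains arbitrarily close pairs of distinct points with the same $r$. Thus $T$ is Lipschitz on no such subset.

\section{Two-sided Laplacian bounds along transport geodesics}\label{sec:lap}

In this section and the next, we fix an admissible function $b$. All geodesics have their endpoints in $\sB$.

\subsection{The heat kernel along a geodesic}
Let $\gamma$ be a geodesic, let $0<s\le2$, and put $k_t:=p_s(\gamma_t,\cdot)$. The curve $t\mapsto k_t$ is Lipschitz in the Hilbert space $L^2(X)$, so it has a derivative $\dot k_t\in L^2(X)$ for a.e. $t$.

\begin{lemma}[Approximate continuity equation]\label{lem:kernel}
Let $(f_t)_{t\in[0,1/2]}\subset\mathcal A$ be a Lipschitz curve in $L^2(X)$ such that $\partial_tf_t+\frac12|\nabla f_t|^2\le\delta$ a.e., for a constant $\delta$. Put
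\begin{equation}\label{adef}
a(t):=\tfrac12e^{2\kappa s}|\dot\gamma|^2+\delta-\frac{\di}{\di t}\big(P_sf_t(\gamma_t)\big).
\end{equation}
Then for a.e. $t$ we have $a(t)\ge0$ and
\begin{equation}\label{cont}
\left|\int_X\dot k_t\,w\di\meas-\int_X\langle\nabla f_t,\nabla w\rangle k_t\di\meas\right|\le\sqrt{2a(t)}\,\|\nabla w\|_{L^\infty}\quad\text{for all $w\in\mathcal A$.}
\end{equation}
\end{lemma}
\begin{proof}
The function $P_sf_t(\gamma_t)=\int_X k_tf_t\di\meas$ is Lipschitz in $t$. Fix $t$ at which both curves are differentiable in $L^2(X)$ and the assumed inequality holds. By the product rule and $\int_X k_t\di\meas=1$,
\begin{equation}\label{alower}
a(t)\ge\tfrac12e^{2\kappa s}|\dot\gamma|^2+\frac12\int_X|\nabla f_t|^2k_t\di\meas-\int_X\dot k_tf_t\di\meas.
\end{equation}
For every $g\in\mathcal A$, the number $\int_X\dot k_t\,g\di\meas$ is the derivative of $P_sg$ along $\gamma$ at $t$. Hence \eqref{BE} gives
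\[
\int_X\dot k_t\,g\di\meas\le e^{\kappa s}|\dot\gamma|\left(\int_X|\nabla g|^2k_t\di\meas\right)^{1/2}\le\tfrac12e^{2\kappa s}|\dot\gamma|^2+\frac12\int_X|\nabla g|^2k_t\di\meas.
\]
Take $g=f_t+\xi w$ with $\xi\in\dR$. Expanding the square and using \eqref{alower}, we obtain
\[
\xi\left(\int_X\dot k_t\,w\di\meas-\int_X\langle\nabla f_t,\nabla w\rangle k_t\di\meas\right)\le a(t)+\frac{\xi^2}2\|\nabla w\|_{L^\infty}^2.
\]
The choice $\xi=0$ gives $a(t)\ge0$, and optimizing in $\xi$ gives \eqref{cont}.
\end{proof}

\subsection{Comparison from both ends}
For a geodesic $\gamma$, $0\le t\le\frac12$ and $0<s\le2$, put
\[
\ell_\gamma(t):=b(\gamma_1)-\frac{1-t}2|\dot\gamma|^2,\qquad E^\gamma_s(t):=P_s\phi_t(\gamma_t)-\ell_\gamma(t).
\]
When $\gap_b(\gamma)=0$ we have $\ell_\gamma(t)=\phi_t(\gamma_t)$, so $E^\gamma_s(t)/s$ is the Laplacian of $\phi_t$ at $\gamma_t$, averaged at scale $\sqrt s$. We also introduce the lower semicontinuous function
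\[
\Lambda_b(x):=1+\sup_{0<s\le2}\frac{(P_s\phi_0-\phi_0)^+(x)}{s}\in[1,\infty].
\]
With the convention $1/\infty=0$, the choice $\lambda=0$ is always allowed below.

\begin{proposition}[Two-sided bound]\label{prop:twosided}
Let $0\le\lambda\le1/\Lambda_b(\gamma_0)$. For $0<s\le2$ and $0\le t\le\frac12$ with $t+\lambda>0$,
\[
-Cs\le E^\gamma_s(t)\le\gap_b(\gamma)+\frac{Cs}{t+\lambda}.
\]
\end{proposition}
\begin{proof}
Taking $y=\gamma_1$ in \eqref{phi} gives $\phi_t(\gamma_t)\ge\ell_\gamma(t)$. The lower bound then follows from \eqref{lower}.

For the upper bound we compare from the other end. For $t>0$, the triangle inequality gives $\dist(\gamma_0,y)^2\le\dist(\gamma_0,z)^2/t+\dist(z,y)^2/(1-t)$. Together with $0\le\phi\le4$, this shows
\[
\phi_t\le\phi_0(\gamma_0)+\frac{q_{\gamma_0}}{t}\quad\text{on $X$.}
\]
At $\gamma_t$ the right-hand side equals $\phi_0(\gamma_0)+\frac t2|\dot\gamma|^2=\ell_\gamma(t)+\gap_b(\gamma)$. Thus \eqref{lapcomp} yields
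\begin{equation}\label{up1}
E^\gamma_s(t)\le\gap_b(\gamma)+Cs/t.
\end{equation}

Next apply Lemma \ref{lem:kernel} with $f_t=\phi_t$ and $\delta=0$, which \eqref{HJ} permits. Since $\ell_\gamma'=\frac12|\dot\gamma|^2$, the inequality $a\ge0$ implies $\frac{\di}{\di t}E_s^\gamma\le Cs$. Moreover $E^\gamma_s(0)=\gap_b(\gamma)+(P_s\phi_0-\phi_0)(\gamma_0)$. Hence
\begin{equation}\label{up2}
E^\gamma_s(t)\le\gap_b(\gamma)+Cs\,\Lambda_b(\gamma_0).
\end{equation}
We conclude by \eqref{up1}, \eqref{up2} and $\min\{1/t,1/\lambda\}\le2/(t+\lambda)$.
\end{proof}

The next lemma shows that $\lambda$ can be taken positive for almost every initial point. It replaces Alexandrov's theorem on second derivatives.

\begin{lemma}[Weak type estimate]\label{lem:weak}
For every $L>0$, we have $\meas(\sB\cap\{\Lambda_b>L\})\le C\meas(\sB)/L$.
\end{lemma}
\begin{proof}
We may assume $L\ge2$. For $\tau>0$, put $g_\tau:=(P_\tau\phi_0-\phi_0)/\tau$. This function has integral zero. It is at least $-C$ by \eqref{lower}, and it is non-negative outside $B_4(o)$, where $\phi_0$ vanishes. Hence
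\[
\|g_\tau\|_{L^1}=2\|g_\tau^-\|_{L^1}\le C\meas(B_4(o))\le C\meas(\sB).
\]
The operator $P_\tau$ is a positive contraction of both $L^1$ and $L^\infty$, and
\[
\frac1j\sum_{i=0}^{j-1}(P_\tau)^ig_\tau=\frac{P_{j\tau}\phi_0-\phi_0}{j\tau}.
\]
By Hopf's maximal ergodic inequality \cite[Section 1.6]{Krengel}, the supremum of these averages over $j\ge1$ exceeds $L-1$ on a set of measure at most $\|g_\tau\|_{L^1}/(L-1)$. For $\tau=2^{-k}$ these sets increase with $k$. Their union contains $\{\Lambda_b>L\}$, because $P_s\phi_0(x)$ is continuous in $s$.
\end{proof}

\section{Distortion estimates for pairs of geodesics}\label{sec:dist}

Let $\gamma,\sigma$ be geodesics and put $\rho(t):=\dist(\gamma_t,\sigma_t)$. The function $\rho$ is $4$-Lipschitz and at most $4$. Fix $\epsilon\in[0,4]$ and $\lambda\ge0$ such that
\begin{equation}\label{standing}
\max\{\gap_b(\gamma),\gap_b(\sigma)\}\le\epsilon^2,\qquad\lambda\le\min\{1/\Lambda_b(\gamma_0),1/\Lambda_b(\sigma_0)\}.
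\end{equation}

\subsection{The time needed to double the distance}
The following is the central estimate of the paper.

\begin{proposition}[Doubling time]\label{prop:doubling}
There is $c_0=c_0(\kappa,N)\in(0,1]$ with the following property. Let $h>0$ satisfy $h\ge\epsilon$. If $\rho$ takes both values $h$ and $2h$ on $I=[t_0,t_1]\subset[0,\frac12]$, then
\[
t_1-t_0\ge c_0(t_0+\lambda).
\]
\end{proposition}
\begin{proof}
We may assume $t_0+\lambda>0$. It suffices to prove the conclusion for a subinterval, so we may also assume $\rho\le2h$ on $I$. With $C_0$ as in \eqref{gauss}, fix $M=M(\kappa,N)\ge2$ such that $\frac7{30}M^2\ge4\log C_0+1$. Put
\[
s:=\frac{h^2}{M^2}\le1,\qquad\Theta:=\frac1{t_0+\lambda}\ge\frac23.
\]
Since $\epsilon^2\le M^2s$, Proposition \ref{prop:twosided} gives
\begin{equation}\label{Ebound}
|E^\gamma_r(t)|+|E^\sigma_r(t)|\le C\Theta s\quad\text{for all $r\in[s,2s]$ and $t\in I$.}
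\end{equation}
Let $k_t:=p_s(\gamma_t,\cdot)$ and $l_t:=p_s(\sigma_t,\cdot)$, and define the smoothed potential
\[
\psi_t:=\frac1s\int_0^sP_r\phi_t\di r\in\mathcal A\cap D(\Delta),\qquad\text{so that}\quad\Delta\psi_t=\frac{P_s\phi_t-\phi_t}{s}.
\]
The curve $t\mapsto\psi_t$ is Lipschitz in $L^2(X)$. By Jensen's inequality, \eqref{BE} and $|\nabla\phi_t|\le C$,
\[
|\nabla\psi_t|^2\le\frac1s\int_0^sP_r(|\nabla\phi_t|^2)\di r+Cs.
\]
With \eqref{HJ}, this gives $\partial_t\psi_t+\frac12|\nabla\psi_t|^2\le Cs$. Thus Lemma \ref{lem:kernel} applies to $f_t=\psi_t$ with $\delta=Cs$, along $\gamma$ and along $\sigma$. Denote the corresponding functions \eqref{adef} by $a_\gamma$ and $a_\sigma$.

\smallskip

\textbf{Step 1}: \textit{We have}
\begin{equation}\label{step1}
\int_I(a_\gamma+a_\sigma)\di t\le C\Theta s,\qquad\int_X|\Delta\psi_t|\,k_t\di\meas\le C\Theta\quad\textit{for all $t\in I$.}
\end{equation}

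\smallskip

By the semigroup property,
\[
P_s\psi_t(\gamma_t)=\ell_\gamma(t)+\bar E(t),\qquad\text{where}\quad\bar E(t):=\frac1s\int_s^{2s}E^\gamma_r(t)\di r.
\]
Hence $a_\gamma\le Cs-\bar E'$. Integrating over $I$ and using \eqref{Ebound} gives the first estimate for $a_\gamma$, and the same argument applies to $a_\sigma$. By \eqref{lower} we have $\Delta\psi_t\ge-C$, so $|\Delta\psi_t|\le\Delta\psi_t+2C$. The second estimate now follows from \eqref{Ebound} and
\[
\int_X(\Delta\psi_t)\,k_t\di\meas=\frac{E^\gamma_{2s}(t)-E^\gamma_s(t)}{s}.
\]

\smallskip

\textbf{Step 2}: \textit{The function $F(t):=p_{2s}(\gamma_t,\sigma_t)$ satisfies}
\begin{equation}\label{step2}
\int_I|(\log F)'|\di t\le C\left(\Theta|I|+\sqrt{\Theta|I|}\right).
\end{equation}
\textit{The same holds for $F_0(t):=p_{2s}(\gamma_t,\gamma_t)$.}

\smallskip

We have $F(t)=\int_X k_tl_t\di\meas$, so $F$ is Lipschitz, and $F'=\int_X(\dot k_tl_t+k_t\dot l_t)\di\meas$ a.e. Apply \eqref{cont} along $\gamma$ with $w=l_t$, and along $\sigma$ with $w=k_t$. The two main terms add up to
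\[
\int_X\langle\nabla\psi_t,\nabla(k_tl_t)\rangle\di\meas=-\int_X(\Delta\psi_t)\,k_tl_t\di\meas.
\]
Therefore, for a.e. $t\in I$,
\begin{equation}\label{Fprime}
|F'|\le\|l_t\|_{L^\infty}\int_X|\Delta\psi_t|\,k_t\di\meas+\sqrt{2a_\gamma}\,\|\nabla l_t\|_{L^\infty}+\sqrt{2a_\sigma}\,\|\nabla k_t\|_{L^\infty}.
\end{equation}
On $I$ we have $\rho^2\le4M^2s$. The lower bound in \eqref{gauss}, the symmetry of the kernel and the Bishop--Gromov inequality give
\[
\frac1{\meas(B_{\sqrt s}(\gamma_t))}+\frac1{\meas(B_{\sqrt s}(\sigma_t))}\le CF(t).
\]
By the upper bounds in \eqref{gauss} and \eqref{gaussgrad}, it follows that
\[
\|l_t\|_{L^\infty}+\sqrt s\,\|\nabla k_t\|_{L^\infty}+\sqrt s\,\|\nabla l_t\|_{L^\infty}\le CF(t).
\]
Inserting this and the second estimate of \eqref{step1} in \eqref{Fprime}, we get
\[
|(\log F)'|\le C\left(\Theta+\sqrt{a_\gamma/s}+\sqrt{a_\sigma/s}\right).
\]
The Cauchy--Schwarz inequality and the first estimate of \eqref{step1} prove \eqref{step2}. Only the upper bound on $\rho$ was used, so the argument also applies with $\sigma$ replaced by $\gamma$.

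\smallskip

\textbf{Step 3}: \textit{Conclusion.}

\smallskip

In the quotient $F_0/F$ the volume factors of \eqref{gauss} cancel, and
\[
\frac{\rho^2}{10s}-2\log C_0\le\log\frac{F_0}{F}\le\frac{\rho^2}{6s}+2\log C_0.
\]
Compare a time at which $\rho^2=4M^2s$ with a time at which $\rho^2=M^2s$. The oscillation of $\log(F_0/F)$ on $I$ is at least
\[
\frac{4M^2}{10}-\frac{M^2}6-4\log C_0\ge1.
\]
By \textit{Step 2}, $1\le C(\Theta|I|+\sqrt{\Theta|I|})$. Hence $\Theta|I|\ge c_0$.
\end{proof}

\subsection{Telescoping over scales}
We can now define the exponent of the introduction by $\beta:=\log2/\log(1+c_0)\ge1$. Recall that $2\alpha=1/(1+\beta)$.

\begin{theorem}[Distortion estimate]\label{thm:dist}
Assume \eqref{standing}, and put $\rho_\epsilon:=\max\{\rho,\epsilon\}$.
\begin{enumerate}
\item For $0\le t_0\le t_1\le\frac12$ with $t_0+\lambda>0$,
\[
\max\{\rho_\epsilon(t_0),\rho_\epsilon(t_1)\}\le2\left(\frac{t_1+\lambda}{t_0+\lambda}\right)^\beta\min\{\rho_\epsilon(t_0),\rho_\epsilon(t_1)\}.
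\]
\item For all $t\in[0,1]$, we have $\rho(t)\le C\rho_\epsilon(1/2)^{2\alpha}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $H$ and $h$ be the maximum and the minimum in (1). We may assume $H>2h$. Let $j\ge1$ be any integer with $2^{-j}H\ge h$. By continuity, $\rho$ takes the values $H,H/2,\dots,2^{-j}H$, which are all at least $\epsilon$, along a monotone sequence of times in $[t_0,t_1]$. By Proposition \ref{prop:doubling}, the quantity $t+\lambda$ grows by a factor of at least $1+c_0$ across each of the $j$ resulting intervals. Hence
\[
2^j=(1+c_0)^{j\beta}\le\left(\frac{t_1+\lambda}{t_0+\lambda}\right)^\beta.
\]
So there is a largest such $j$, and for it $H<2^{j+1}h$. This proves (1).

For (2), let $0<\tau\le\frac12$. We use (1) with $\lambda=0$ on $[\tau,\frac12]$, and the Lipschitz bound for $\rho$ on $[0,\tau]$. This gives
\[
\max_{[0,1/2]}\rho\le2(2\tau)^{-\beta}\rho_\epsilon(1/2)+4\tau.
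\]
Choose $2\tau=(\rho_\epsilon(1/2)/4)^{2\alpha}$, or let $\tau\to0$ if $\rho_\epsilon(1/2)=0$. We obtain (2) on $[0,\frac12]$. By (2) of Lemma \ref{lem:dual}, the reversed geodesics satisfy \eqref{standing} for $b^*$, with the same $\epsilon$ and with $\lambda=0$. This gives (2) on $[\frac12,1]$.
\end{proof}

\begin{corollary}[Coercivity of the gap]\label{cor:coercive}
Let $x,y,y'\in\sB$ satisfy $\Lambda_b(x)<\infty$ and $\gap_b(x,y)=0$. Then
\[
\dist(y,y')\le C\Lambda_b(x)^{1-2\alpha}\,\gap_b(x,y')^{\alpha}.
\]
\end{corollary}
\begin{proof}
Let $\gamma$ and $\sigma$ be geodesics from $x$ to $y$ and to $y'$. Take $\epsilon^2=\gap_b(x,y')$ and $\lambda=1/\Lambda_b(x)$. Since $\rho_\epsilon(0)=\epsilon$, (1) of Theorem \ref{thm:dist} gives $\rho_\epsilon(1/2)\le2(2\Lambda_b(x))^\beta\epsilon$. Now apply (2) at $t=1$, and note that $2\alpha\beta=1-2\alpha$.
\end{proof}

\section{Proof of the main regularity and stability theorems}\label{sec:proofs}

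\subsection{The shortening principle}
\begin{proof}[Proof of Theorem \ref{thm:short}]
By \eqref{monotone}, the plan $\frac12(\delta_{(\gamma_0,\gamma_1)}+\delta_{(\sigma_0,\sigma_1)})$ is optimal. By Lemma \ref{lem:dual}, \eqref{standing} holds with $\epsilon=\lambda=0$ for some admissible $b$, and also for the reversed geodesics and $b^*$. Thus (2) is contained in Theorem \ref{thm:dist}.

The same theorem compares $\rho(t_0)$ and $\rho(t_1)$ with the factor $2(t_1/t_0)^\beta$ if $t_1\le\frac12$, and with the factor $2((1-t_0)/(1-t_1))^\beta$ if $t_0\ge\frac12$. If $t_0<\frac12<t_1$, passing through the time $\frac12$ gives the factor $4(4t_0(1-t_1))^{-\beta}$, and in this case $t_1(1-t_0)\ge\frac14$. Each factor is therefore at most $Q$, which proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:interp}]
By \cite[Chapter 7]{Villani}, there is a probability measure $\Pi$ on geodesics such that $\mu_t$ is the law of $\gamma_t$ and the law of $(\gamma_{t},\gamma_{t'})$ is optimal for all $t,t'$. Its support is compact, so $\supp\mu_t=\{\gamma_t:\gamma\in\supp\Pi\}$. Any two elements of $\supp\Pi$ form a monotone pair. By Theorem \ref{thm:short}, the map $\gamma_{t_0}\mapsto\gamma_{t_1}$ is well defined and $Q$-bi-Lipschitz.
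\end{proof}

\subsection{Differentiability and the Jacobian equation}
\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $\pi$ be the plan induced by $T$. To prove (1), take $b$ and $b^*$ from Lemma \ref{lem:dual}. If $(x,T(x))\in\supp\pi$, put
\[
\Xi(x):=\max\{\Lambda_b(x),\Lambda_{b^*}(T(x))\},\qquad G(x):=4\,(2\,\Xi(x))^{2\beta}.
\]
Otherwise put $G(x):=\infty$. Since $\mu$ and $\nu=T_\sharp\mu$ are absolutely continuous, Lemma \ref{lem:weak} shows that $G$ is finite $\mu$-a.e. If $\mu,\nu\in\mathcal P_A$, the same lemma gives
\[
\mu(\{G>L\})\le CA\,L^{-1/(2\beta)}\le CA\,L^{-\alpha}\quad\text{for $L\ge1$.}
\]

Let $x,x'\in\{G\le L\}$, and put $\lambda:=1/\max\{\Xi(x),\Xi(x')\}$. Choose geodesics $\gamma$ from $x$ to $T(x)$ and $\sigma$ from $x'$ to $T(x')$. By (1) of Theorem \ref{thm:dist} with $\epsilon=0$, the numbers $\rho(0)$ and $\rho(1/2)$ agree up to the factor $2(2/\lambda)^\beta$. Applying it to the reversed geodesics and $b^*$, we get the same for $\rho(1)$ and $\rho(1/2)$. Since $4(2/\lambda)^{2\beta}\le L$, this proves (1).

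For (2), note that the normalized restrictions of $\pi$ to the sets $\bar B_j(o)\times\bar B_j(o)$ are optimal and have absolutely continuous marginals. The reversed plan is also induced by a map \cite{GRS}, so $T$ is injective on a Borel set of full $\mu$-measure. Hence, by (1), $\mu$-almost all of $X$ is covered by countably many Borel sets $Z$ inside this set, on each of which $T$ is bi-Lipschitz. Since $\mu,\nu\ll\meas$, we may assume that $Z\subset U_i$ and $T(Z)\subset U_j$ for two of the charts in Section \ref{ss:rect}.

The map $\chi_j\circ T\circ\chi_i^{-1}$ is bi-Lipschitz on $\chi_i(Z)$. By Rademacher's theorem, applied to a Lipschitz extension, it has an invertible approximate differential at almost every point of $\chi_i(Z)$. For every Borel set $S\subset Z$, the change of variables formula in these charts gives
\[
\int_Sf_0\theta\di\haus^n=\mu(S)=\nu(T(S))=\int_{T(S)}f_1\theta\di\haus^n=\int_S\big((f_1\theta)\circ T\big)\,|\det DT|\di\haus^n.
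\]
As $S$ is arbitrary, \eqref{jacobian} follows.
\end{proof}

\subsection{Stability}
\begin{proof}[Proof of Theorem \ref{thm:stab}]
We treat both statements together. Put $\delta:=W_1(\mu,\mu')+W_1(\nu,\nu')\le4$. Let $b$ and $b'$ be the admissible functions given by Lemma \ref{lem:dual} for $\pi$ and $\pi'$, with potentials $\phi$ and $\phi'$. The gaps are non-negative, $\gap_b$ vanishes on $\supp\pi$, and $\gap_{b'}$ vanishes on $\supp\pi'$. Therefore
\begin{align*}
\int\gap_b\di\pi'&\le\int(\gap_b-\gap_{b'})\di(\pi'-\pi)\\
&=\int(\phi_0-\phi_0')\di(\mu'-\mu)-\int(b-b')\di(\nu'-\nu)\le4\delta,
\end{align*}
because all four functions are $2$-Lipschitz on $\sB$.

By the gluing lemma, there is a probability measure $\omega$ on triples $(x,x',y')\in\sB^3$ under which $(x,x')$ is a $W_1$-optimal coupling of $\mu$ and $\mu'$, and $(x',y')$ has law $\pi'$. Since $\gap_b$ is $4$-Lipschitz in its first variable,
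\[
\int\gap_b(x,y')\di\omega\le8\delta.
\]
Put $q:=(1-2\alpha)/(1-\alpha)<1$. Lemma \ref{lem:weak} and $\mu\in\mathcal P_A$ give $\int\Lambda_b^q\di\mu\le CA$. By Corollary \ref{cor:coercive} and H\"older's inequality,
\begin{equation}\label{final}
\int\dist(T(x),y')\di\omega\le C\left(\int\Lambda_b^q\di\mu\right)^{1-\alpha}\left(\int\gap_b(x,y')\di\omega\right)^{\alpha}\le CA\,\delta^\alpha.
\end{equation}

If $\mu'=\mu$, then $x'=x$ and $y'=T'(x)$ hold $\omega$-a.e., so \eqref{final} is (1). In general, the law of $((x,T(x)),(x',y'))$ under $\omega$ is a coupling of $\pi$ and $\pi'$. Hence $W_1(\pi,\pi')\le\delta+CA\delta^\alpha\le CA\delta^\alpha$, which is (2).
\end{proof}

\end{document}
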